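\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\dd}{\mathrm d}
\newcommand{\cart}{\operatorname{cart}^{\mathbf p}}
\newcommand{\sobo}{\operatorname W}
\newcommand{\lebe}{\operatorname L}
\newcommand{\hold}{\operatorname C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathcal G}
\newcommand{\Ex}{\mathbf E}

\begin{document}
\title[Partial regularity of Cartesian minimizers]{Functionals controlled by the minors and\\ the partial regularity of Cartesian minimizers}
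\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Partial regularity, polyconvexity, quasiconvexity, non-standard growth, Cartesian maps, optimal transport.}

\begin{abstract}
We prove $\hold^\infty$-partial regularity for minimizers of polyconvex and, more generally, strongly quasiconvex functionals $\int_\Omega F(\nabla u)\dif x$, $u\colon\Omega\subset\R^n\to\R^N$, whose integrands grow like $\sum_k|M_k(\nabla u)|^{p_k}$. Here $M_k$ collects the minors of order $k$, the exponents satisfy $p_1\geq p_2\geq\dots>1$, and the competitors are the Cartesian maps of \textsc{Giaquinta, Modica \& Sou\v cek}. For $n=3$ no further condition on the exponents is needed. In any dimension it suffices that $p_k<1+\frac2k$ for $2\leq k\leq n-2$. For equal exponents this covers the range $1<p<\frac n{n-2}$, whereas the theory going back to \textsc{Fusco \& Hutchinson} requires $p>n-1$.

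The proof follows the good layer strategy that \textsc{Gmeineder \& Kristensen} developed for $(p,q)$-growth. Its averaging step is replaced by composition with a $1$-Lipschitz map of the target that lowers the rank of the gradient. We construct this map by optimal transport.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Aim and scope}
In elasticity and in geometry one meets variational integrals
\begin{align}\label{eq:F}
\mathscr F[u;\Omega]:=\int_\Omega F(\nabla u)\dif x,\qquad u\colon\Omega\subset\R^n\to\R^N,
\end{align}
whose size is measured by all the minors of $\nabla u$. Let $n,N\geq2$ and $m:=\min\{n,N\}$. Write $M_k(z)$ for the vector of $k\times k$ minors of $z\in\R^{N\times n}$, and put $M(z):=(M_1(z),\dots,M_m(z))$. Two basic examples are the powers of the area element,
\begin{align}\label{eq:area}
F(z)=\det(I+z^\top z)^{\frac p2}=(1+|M(z)|^2)^{\frac p2},\qquad p>1,
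\end{align}
and, for $n=N=3$, the integrands
\begin{align}\label{eq:elastic}
F(z)=(1+|z|^2)^{\frac{p_1}2}+(1+|\operatorname{cof}z|^2)^{\frac{p_2}2}+(1+|\det z|^2)^{\frac{p_3}2}.
\end{align}
Both are \emph{polyconvex}, that is, convex functions of $M(z)$. The existence theory for such integrands began with \textsc{Ball}~\cite{Ball} and was extended by \textsc{M\"uller, Qi \& Yan}~\cite{MQY}. \textsc{Giaquinta, Modica \& Sou\v cek}~\cite{GMS89,GMS} showed that minimizers exist for \emph{all} exponents larger than one, provided the competitors are maps whose graphs have no holes. The present paper is about the regularity of these minimizers.

For strongly quasiconvex integrands of standard growth, \textsc{Evans}~\cite{Evans} and \textsc{Acerbi \& Fusco}~\cite{AF} proved \emph{partial regularity}: minimizers are smooth outside a relatively closed Lebesgue nullset. In that setting the dimension of the singular set is estimated in \cite{KM,DKMS}. Singular points do occur, even for planar strongly polyconvex problems, by a recent example of \textsc{Guerra \& Tione}~\cite{GT}.

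The integrand \eqref{eq:area} is far from having standard growth. It lies between $|z|^p$ and $c(1+|z|^{q})$ with $q=mp$, and with no smaller $q$. The theory of quasiconvex $(p,q)$-growth functionals, developed by \textsc{Fonseca \& Mal\'y}~\cite{FM}, \textsc{Schmidt}~\cite{Schmidt} and \textsc{Gmeineder \& Kristensen}~\cite{GK}, concerns ratios $\frac qp<\frac n{n-1}$ and therefore does not apply.

The first results that use the structure of the minors are due to \textsc{Fusco \& Hutchinson}~\cite{FH}. When all minors carry the same exponent $p$, their theorem and its later extensions need
\begin{align}\label{eq:threshold}
p>n-1.
\end{align}
The source of this condition is easy to locate. Multiplying a map $v$ by a cut-off function produces minors of order $k$ that have size $|v|\,|M_{k-1}(\nabla v)|$. These lie in $\lebe^p$ if $v$ is bounded, and \eqref{eq:threshold} makes $v$ bounded on almost every sphere. For $p<n-1$, a map of arbitrarily small energy can be unbounded on every sphere. As far as we know, no partial regularity theorem for \eqref{eq:area} was available in this regime.

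Our aim is therefore
\begin{itemize}
\item[(i)] to remove the lower bound on the exponents \emph{entirely in three dimensions},
\item[(ii)] to prove partial regularity \emph{in every dimension} for exponents down to $1$, and
\item[(iii)] to do so for \emph{signed, quasiconvex} integrands and not only for polyconvex ones.
\end{itemize}

\subsection{Cartesian maps and notions of minimality}\label{sec:cart}
Throughout we fix exponents
\begin{align}\label{eq:monotone}
\mathbf p=(p_1,\dots,p_m),\qquad p_1\geq p_2\geq\dots\geq p_m>1.
\end{align}
Let $\Omega\subset\R^n$ be open and bounded. If $u\in\sobo^{1,1}(\Omega;\R^N)$ has integrable minors, then its graph defines an integer rectifiable $n$-current of finite mass by
\[
\gr_u(\omega):=\int_\Omega(\id,u)^*\omega .
\]
Here $\omega$ is a smooth $n$-form with compact support in $\Omega\times\R^N$, and the pull-back is computed from $\nabla u$. The map $u$ is \emph{Cartesian} if $\partial\gr_u=0$ in $\Omega\times\R^N$. We put
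\[
\cart(\Omega):=\{u\ \text{Cartesian}\colon\ M_k(\nabla u)\in\lebe^{p_k}(\Omega)\ \text{for }1\leq k\leq m\}.
\]
The Cartesian condition is local, and it holds for all $u\in\sobo^{1,m}$. It rules out cavities, which destroy lower semicontinuity for small exponents \cite{BM}. It is preserved when a smooth map $\phi$ is added to $u$, because $(x,y)\mapsto(x,y+\phi(x))$ is a diffeomorphism.

\begin{definition}[Minimality]
A map $u\in\cart(\Omega)$ is a \emph{minimizer on $\Omega$} if $\mathscr F[u;\Omega]\leq\mathscr F[w;\Omega]$ for all $w\in\cart(\Omega)$ such that $w-u$ has compact support in $\Omega$. A map is a \emph{local minimizer} in $\Omega$ if it is a minimizer on some neighbourhood of each point of $\Omega$.
\end{definition}

A minimizer on $\Omega$ is also a minimizer on every open subset of $\Omega$.

\section{Main results}
Let $V_p(z):=(1+|z|^2)^{p/2}-1$. Our reference integrand is
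\[
\Phi(z):=\sum_{k=1}^mV_{p_k}(M_k(z)).
\]
We write $Q_r(x_0):=x_0+(-r,r)^n$ and $Q_r:=Q_r(0)$, and we impose the following hypotheses on $F\colon\R^{N\times n}\to\R$.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} There is $L>0$ such that $|F(z)|\leq L(1+\Phi(z))$ for all $z$.
\item\label{H2} For every $\Lambda>0$ there is $\ell_\Lambda>0$ such that
\[
\int_{Q_1}F(A+\nabla\varphi)-F(A)\dif x\geq\ell_\Lambda\int_{Q_1}\Phi(\nabla\varphi)\dif x
\]
for all $|A|\leq\Lambda$ and all compactly supported $\varphi\in\cart(Q_1)$.
\item\label{H3} $F\in\hold^\infty(\R^{N\times n})$.
\end{enumerate}
Hypothesis \ref{H2} is strong quasiconvexity, tested in the class in which we minimize. Our condition on the exponents is
\begin{align}\label{eq:E}
kp_k<j+1\quad\text{for all integers $j,k$ with}\quad p_1\leq j\leq n-1,\quad 2\leq k\leq\min\{j-1,N\}.
\end{align}
It is \emph{void if $n\leq3$}, and also if $p_1>n-1$. In every dimension it holds as soon as $p_k<1+\frac2k$ for $2\leq k\leq\min\{n-2,N\}$.

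Denote by $(\nabla u)_{x_0,r}$ the mean of $\nabla u$ over $Q_r(x_0)$, and define the \emph{excess}
\[
\Ex[u;x_0,r]:=\fint_{Q_r(x_0)}\Phi\big(\nabla u-(\nabla u)_{x_0,r}\big)\dif x.
\]

\begin{theorem}[$\varepsilon$-regularity]\label{thm:main}
Let $\mathbf p$ satisfy \eqref{eq:monotone} and \eqref{eq:E}, and let $F$ satisfy \ref{H1}--\ref{H3}. For every $\Lambda>0$ there is $\varepsilon_\Lambda=\varepsilon_\Lambda(n,N,\mathbf p,F,\Lambda)>0$ with the following property. If $u$ is a minimizer on $Q_r(x_0)$ with
\[
|(\nabla u)_{x_0,r}|\leq\Lambda\qquad\text{and}\qquad\Ex[u;x_0,r]\leq\varepsilon_\Lambda,
\]
then $u\in\hold^\infty(Q_{r/2}(x_0);\R^N)$.

Consequently, every local minimizer $u$ in $\Omega$ is of class $\hold^\infty$ outside the set
\[
\Sigma_u:=\Big\{x\in\Omega\colon\ \liminf_{r\searrow0}\Ex[u;x,r]>0\ \text{ or }\ \limsup_{r\searrow0}|(\nabla u)_{x,r}|=\infty\Big\},
\]
which is relatively closed and satisfies $\mathscr L^n(\Sigma_u)=0$.
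\end{theorem}

For polyconvex integrands this combines with the existence theory as follows.

\begin{corollary}[Polyconvex integrands]\label{cor:poly}
Let $\mathbf p$ satisfy \eqref{eq:monotone} and \eqref{eq:E}. Let $F(z)=G(M(z))$, where $G$ is a smooth function of $X=(X_1,\dots,X_m)$ such that
\begin{align}\label{eq:G}
\begin{split}
&\tfrac1L\sum_k|X_k|^{p_k}-L\leq G(X)\leq L\Big(1+\sum_k|X_k|^{p_k}\Big),\\
&G''(X)[Y,Y]\geq\lambda(X)|Y_1|^2
\end{split}
\end{align}
for all $X,Y$, with $L>0$ and a continuous function $\lambda>0$. Then $F$ satisfies \ref{H1}--\ref{H3}. If $\Omega\Subset\Omega'$ are open and bounded and $u_0\in\cart(\Omega')$, then $\mathscr F[-;\Omega]$ attains its minimum among the maps $u\in\cart(\Omega')$ that equal $u_0$ outside $\Omega$. Every such minimizer is smooth on an open subset of $\Omega$ of full measure.
\end{corollary}

Thus minimizers for \eqref{eq:elastic} are partially regular whenever $p_1\geq p_2\geq p_3>1$. Minimizers for \eqref{eq:area} are partially regular for every $p>1$ if $n\leq3$, and for
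\begin{align}\label{eq:range}
1<p<1+\frac2{\min\{n-2,N\}}\qquad\text{if }n\geq4.
\end{align}
The main new tool is the following statement, which does not involve a functional.

\begin{theorem}[Rank reduction]\label{thm:rank}
For $1\leq j\leq N$ there is $\kappa=\kappa(j,N)$ with the following property. Let $D\subset\R^j$ be open and bounded, let $g\in\sobo^{1,1}(D;\R^N)$, and let $E\subset D$ be a measurable set on which $M_j(\nabla g)$ is integrable. Then there is a \emph{$1$-Lipschitz} map $P\colon\R^N\to\R^N$ such that
\[
\sup_{y\in\R^N}|P(y)-y|\leq\kappa\Big(\int_E|M_j(\nabla g)|\dif x\Big)^{\frac1j}\quad\text{and}\quad M_j(\nabla(P\circ g))=0\ \text{ a.e. in }E.
\]
\end{theorem}

\subsection{Comparison with earlier results}
\textsc{Fusco \& Hutchinson}~\cite{FH} treat, among other examples, the integrand $|z|^2+|z|^p+|\operatorname{cof}z|^p+|\det z|^p$ with $p>2$ in three dimensions. \textsc{Esposito \& Mingione}~\cite{EM} admit degenerate integrands, and \textsc{Hamburger}~\cite{Ham} admits dependence on $x$ and $u$. We pursue neither of these two directions. \textsc{Carozza \& Passarelli di Napoli}~\cite{CP} reach $p_1=2$ for $n=N=3$ when $1<p_3<p_2<2$. A strict drop of the exponents leaves room to estimate the products $|v|\,|M_{k-1}(\nabla v)|$ by H\"older's inequality. Theorem~\ref{thm:main} needs no such drop, and it allows $p_1$ to be arbitrarily close to $1$ in every dimension.

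For $n\geq4$ we do not obtain the full range. With equal exponents, the values of $p$ from the upper bound in \eqref{eq:range} up to $n-1$ remain open, and we do not claim that \eqref{eq:E} is necessary.

\subsection{Main points and novelties}
\subsubsection{Good layers.} The plan of the proof is taken from \textsc{Gmeineder \& Kristensen}~\cite{GK}, who build on \cite{FM,Schmidt}. One selects a boundary on which the minimizer is well controlled. One then modifies the minimizer in a layer on either side of it, without changing the trace. Quasiconvexity is tested with one modification and minimality with the other, so that only the energies of the two layers remain to be estimated.

The estimate succeeds because a layer has one more dimension than the boundary that carries the data. In \cite{GK} this is used to pass from $\lebe^p$ to $\lebe^q$ with $q<\frac{np}{n-1}$. Here the additional dimension is the term $+1$ in \eqref{eq:E}.

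\subsubsection{Extension without averaging.} The trace-preserving operator of \cite{GK} is built from local averages. Averaging does not respect minors: a map into a curve has $M_2=0$, but its averages in general do not. We fill the layers cell by cell instead, as in the interpolation lemma of \textsc{Luckhaus}~\cite{Luck}.

On a cell of dimension $j+1$, the $0$-homogeneous extension of boundary values $g$ has minors of order $k$ of size $r^{-k}|M_k(\nabla g)|$, however large $g$ itself is. For $k=j$ this extension has two defects. It needs $jp_j<j+1$, and it opens a cavity at the centre, so that it is not a competitor. Both defects disappear if $\nabla g$ has rank less than $j$. Theorem~\ref{thm:rank} achieves this at the cost of a \emph{bounded} displacement, to which the usual cut-off applies.

\subsubsection{Contractions from optimal transport.} The \textsc{Federer--Fleming} projection \cite[4.2.9]{Fed} also lowers the rank with a small displacement. Its Lipschitz constant is unbounded near the centres of projection, and this spoils the $\lebe^p$-bounds on the lower minors. We compose infinitesimal contractions along the gradients of convex functions instead.

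The convex functions are those from the transport proof of the isoperimetric inequality \cite[Ch.~6]{Villani}. \textsc{Castillon}~\cite{Cas} used transport after projection onto a plane in the study of submanifolds, and \textsc{Serre}~\cite{Serre} used the same potentials as test functions for positive tensors. For subsets of the plane, Lipschitz maps that collapse a set of small measure were constructed by \textsc{Preiss} with a combinatorial covering argument; see \textsc{Alberti, Cs\"ornyei \& Preiss}~\cite{ACP}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects notation and background. Theorem~\ref{thm:rank} is proved in Section~\ref{sec:rank}, and the good layers are constructed in Section~\ref{sec:layers}. Section~\ref{sec:lin} treats linearisations and Section~\ref{sec:cacc} the Caccioppoli inequality. Section~\ref{sec:proof} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:poly}, and ends with a by-product of Theorem~\ref{thm:rank}.

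\section{Preliminaries}\label{sec:prelim}
\subsection{General notation}
We write $|\cdot|$ for the Hilbert--Schmidt norm, $\|\cdot\|$ for the operator norm and $\omega_j$ for the volume of the unit ball in $\R^j$. The definitions of $M_k$ and $\Phi$ apply to all matrices with $N$ rows and at most $n$ columns. We set $M_0:=1$, and $M_k(z):=0$ if $k$ exceeds the number of rows or columns. We abbreviate $V:=V_{p_1}$ and $\bar p:=\max\{2,p_1\}$. Constants $c$ may change from line to line and always may depend on $n$, $N$ and $\mathbf p$.

If $P$ is $1$-Lipschitz and $g\in\sobo^{1,1}$, then almost everywhere $|\nabla(P\circ g)\xi|\leq|\nabla g\,\xi|$ for all vectors $\xi$. Hence
\begin{align}\label{eq:chain}
\nabla(P\circ g)=B\,\nabla g\quad\text{a.e., with a matrix field $B$ such that }\|B\|\leq1.
\end{align}

\subsection{Reference integrand estimates}
The function $V_p$ is convex. It is comparable to $|z|^2$ for $|z|\leq1$ and to $|z|^p$ for $|z|\geq1$, and $V_q\leq V_p$ if $q\leq p$. Moreover, $V(sz)\leq sV(z)$ for $0\leq s\leq1$ and $V(sz)\leq cs^{\bar p}V(z)$ for $s\geq1$.

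\begin{lemma}\label{lem:Phi}
Let $\Lambda\geq1$. The following hold with constants that may depend on $\Lambda$.
\begin{enumerate}
\item\label{Pa} $|M_k(BzC)|\leq\|B\|^k\|C\|^k|M_k(z)|$. In particular, $\Phi(BzC)\leq c\,\Phi(z)$ if $\|B\|,\|C\|\leq\Lambda$.
\item\label{Pb} $\Phi(z+\eta)\leq c(\Phi(z)+|\eta|^2)$ if $|\eta|\leq\Lambda$.
\item\label{Pc} $\Phi(z-A)\leq c\sum_kV_{p_k}(M_k(z)-M_k(A))$ if $|A|\leq\Lambda$.
\item\label{Pd} $\Phi(z)$ is comparable to $|z|^2$ for $|z|\leq\Lambda$, and to $1+\sum_k|M_k(z)|^{p_k}$ for $|z|\geq1$. In particular, $|z|\leq c(\Phi(z)+\Phi(z)^{1/2})$, and $|M_k(z)|\leq c\,\Phi(z)$ for $k\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion \ref{Pa} holds because $M_k(z)$ is the matrix of $\bigwedge^kz$. Assertion \ref{Pd} follows from $|M_k(z)|\leq c|z|^k$. For the other two, expand
\begin{align}\label{eq:expand}
M_k(z+\eta)=\sum_{i=0}^k\beta_{k,i}\big(M_i(z),M_{k-i}(\eta)\big)
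\end{align}
with fixed bilinear maps $\beta_{k,i}$. Since $V_{p_k}\leq V_{p_i}$ for $1\leq i\leq k$, this gives \ref{Pb}. For \ref{Pc}, take $\eta=-A$ and subtract the same identity at $z=A$. The result expresses $M_k(z-A)$ linearly through the differences $M_i(z)-M_i(A)$, $1\leq i\leq k$.
\end{proof}

\subsection{Graphs over cubical complexes}\label{sec:graphs}
A \emph{$j$-cell} is a closed, oriented, $j$-dimensional cube in $\R^n$ with edges parallel to the axes. A \emph{complex} is a finite set of cells of one cubical lattice that contains all faces of its members. For a $j$-cell $\sigma$ and a map $g\in\sobo^{1,1}(\sigma;\R^N)$ with integrable minors, define the $j$-current $\gr_{g,\sigma}$ in $\R^n\times\R^N$ as in Section~\ref{sec:cart}. For a vertex $x$ it is the Dirac mass at $(x,g(x))$.

\begin{definition}
A \emph{Cartesian family} on a complex assigns a value in $\R^N$ to each vertex and a map $g_\sigma\in\sobo^{1,1}(\sigma;\R^N)$ with $\Phi(\nabla g_\sigma)\in\lebe^1(\sigma)$ to each cell $\sigma$ of positive dimension. We require that $g_\sigma$ has trace $g_{\sigma'}$ on each facet $\sigma'$ of $\sigma$, and that
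\begin{align}\label{eq:stokes}
\partial\gr_{g,\sigma}=\gr_{g,\partial\sigma}:=\sum_{\sigma'}\gr_{g,\sigma'},
\end{align}
where the facets carry the induced orientation.
\end{definition}

We use two standard facts on currents \cite[4.1.9, 4.1.14, 4.1.30]{Fed}. First, the push-forward of a locally integral current commutes with $\partial$ for every locally Lipschitz map that is proper on the support. Second, if a current acts by pull-back along $(\id,g)$, then its push-forward under such a map $H$ acts by pull-back along $H\circ(\id,g)$. The latter is the area formula, applied on countably many sets on which $g$ is Lipschitz.

We also need that
\begin{align}\label{eq:null}
\int_{Q_1}M_k(\nabla\varphi)\dif x=0\qquad(1\leq k\leq m)
\end{align}
for compactly supported $\varphi\in\cart(Q_1)$. To see this, test $\partial\gr_\varphi=0$ with the form $\chi(x)\psi(y/R)\,y^{i_1}\dd y^{i_2}\wedge\dots\wedge\dd y^{i_k}\wedge\dd x^J$ and let $R\to\infty$. Here $\chi$ and $\psi$ are cut-off functions that equal $1$ near the support of $\varphi$ and near $0$, respectively.

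Finally, we recall the closure theorem \cite[Vol.~I, Sec.~3.3]{GMS}. \emph{If $u_l\in\cart(\Omega)$ converge to $u$ in $\lebe^1$ and each $M_k(\nabla u_l)$ is bounded in $\lebe^{p_k}$, then $u\in\cart(\Omega)$ and $M_k(\nabla u_l)\rightharpoonup M_k(\nabla u)$ in $\lebe^{p_k}$.}

\subsection{Convex potentials and Legendre--Hadamard elliptic systems}
\begin{lemma}\label{lem:brenier}
Let $K\subset\R^j$ be compact and let $a>0$ satisfy $\mathscr L^j(K)\leq a$. Then there is a smooth convex function $\phi$ on $\R^j$ with bounded Hessian such that
\[
|\nabla\phi|\leq(2a/\omega_j)^{1/j}\ \text{ on }\R^j,\qquad\Delta\phi\geq j\ \text{ on }K.
\]
\end{lemma}
\begin{proof}
Choose a non-empty bounded open set $U\supset K$ with $\mathscr L^j(U)\leq2a$. Let $\varrho$ be the radius of a ball with the same volume. By the theorems of \textsc{Brenier}~\cite{Brenier} and \textsc{McCann}~\cite[Thm.~4.4]{McCann}, there is a convex, $\varrho$-Lipschitz function $\phi_0$ on $\R^j$ whose Alexandrov Hessian has determinant $1$ a.e.\ in $U$. Its gradient is the optimal transport map from $U$ to the ball of radius $\varrho$ about the origin.

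By the inequality between the arithmetic and geometric means, this Hessian has trace at least $j$ a.e.\ in $U$. The singular part of $\Delta\phi_0$ is non-negative, so $\Delta\phi_0\geq j$ in $U$ in the sense of distributions. Now mollify $\phi_0$ at a scale below $\operatorname{dist}(K,\partial U)$.
\end{proof}

Let $\mathbb A$ be a constant symmetric bilinear form on $\R^{N\times n}$ that is Legendre--Hadamard elliptic. The following hold with constants depending only on $n$, $N$, $|\mathbb A|$ and the ellipticity constant; see \cite[Ch.~10]{Giusti} and \cite[Prop.~2.10]{CFM}.
\begin{enumerate}[label={\rm(L\arabic*)}]
\item\label{L1} For $f\in\lebe^\infty(Q_{3/4};\R^N)$ there is a map $\psi$ with $\operatorname{div}(\mathbb A\nabla\psi)=f$ in $Q_{3/4}$ and $\|\psi\|_{\sobo^{1,\infty}}\leq c\|f\|_{\lebe^\infty}$.
\item\label{L2} If $\operatorname{div}(\mathbb A\nabla h)=0$ in $Q_{3/4}$, then $\sup_{Q_{1/2}}(|\nabla h|+|\nabla^2h|)\leq c\int_{Q_{3/4}}|\nabla h|\dif x$.
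\end{enumerate}
For \ref{L1}, extend $f$ by zero, solve the Dirichlet problem on a larger ball and use the $\sobo^{2,2n}$-estimate.

\section{Rank-reducing contractions}\label{sec:rank}
We first show that the $j$-dimensional volume of a map can always be decreased a little by a contraction of the target. The displacement needed is proportional to the relative gain. Put $\nu:=\binom Nj$.

\begin{lemma}[Infinitesimal contraction]\label{lem:step}
Let $f\colon\R^j\to\R^N$ be Lipschitz, let $K\subset\R^j$ be compact, and suppose that $a:=\int_K|M_j(\nabla f)|\dif x>0$. For all sufficiently small $t>0$ there is a smooth $1$-Lipschitz map $R\colon\R^N\to\R^N$ such that
\[
\sup|R-\id|\leq t\nu\Big(\frac{2a}{\omega_j}\Big)^{\frac1j},\qquad\int_K|M_j(\nabla(R\circ f))|\dif x\leq e^{-\frac{tj}{2\nu}}a.
\]
\end{lemma}
\begin{proof}
Let $\pi_I\colon\R^N\to\R^j$ run through the $\nu$ coordinate projections. By the area formula, each compact set $\pi_If(K)$ has measure at most $a$. Let $\phi_I$ be the function that Lemma~\ref{lem:brenier} associates with it, and put
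\[
\phi:=\sum_I\phi_I\circ\pi_I,\qquad S:=\nabla^2\phi\geq0,\qquad R:=\id-t\nabla\phi.
\]
If $t\sup\|S\|\leq1$, then $0\leq\nabla R=I-tS\leq I$. So $R$ is $1$-Lipschitz, and it satisfies the first estimate.

Let $x\in K$ be a point at which $f$ is differentiable and $\nabla f(x)$ has rank $j$. Write $\nabla f(x)=OB$, where $O\in\R^{N\times j}$ has orthonormal columns and $B\in\R^{j\times j}$. By the Cauchy--Binet formula, $\sum_I\det(\pi_IO)^2=1$. Hence $\det(\pi_IO)^2\geq1/\nu$ for some $I$. All singular values of $\pi_IO$ are at most $1$, so $(\pi_IO)(\pi_IO)^\top\geq\frac1\nu I$. Evaluating $S$ at $f(x)$ and using the convexity of all summands of $\phi$, we find
\[
\operatorname{tr}(O^\top SO)\geq\operatorname{tr}\big(\nabla^2\phi_I\,(\pi_IO)(\pi_IO)^\top\big)\geq\frac1\nu\Delta\phi_I(\pi_If(x))\geq\frac j\nu.
\]
Since $(I-tS)^2\leq I-tS$, it follows that
\begin{align*}
|M_j(\nabla(R\circ f)(x))|&=|\det B|\,\det\big(O^\top(I-tS)^2O\big)^{\frac12}\\
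&\leq|\det B|\,\det\big(I-tO^\top SO\big)^{\frac12}\leq e^{-\frac{tj}{2\nu}}|M_j(\nabla f(x))|.
\end{align*}
Where $\nabla f$ has rank less than $j$, both sides vanish. Integration over $K$ gives the second estimate.
\end{proof}

The admissible step size $t$ is not under control, so we do not iterate the lemma. We use a variational argument instead.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $\kappa:=4\nu^2(2/\omega_j)^{1/j}$.

\emph{Step 1. Compact sets.} Let $K\subset E$ be a compact set on which $g$ agrees with a Lipschitz map $\widetilde g\colon\R^j\to\R^N$. For $1$-Lipschitz maps $P\colon\R^N\to\R^N$ define
\[
a_K(P):=\int_K|M_j(\nabla(P\circ\widetilde g))|\dif x,\qquad\mathcal J(P):=\sup|P-\id|+\kappa\,a_K(P)^{1/j}.
\]
In the definition of $a_K$ we may replace $\widetilde g$ by $g$, because the gradients of $P\circ\widetilde g$ and $P\circ g$ agree a.e.\ on $K$.

If $1$-Lipschitz maps $P_l$ converge locally uniformly to $P$, then $P_l\circ\widetilde g\to P\circ\widetilde g$ weakly* in $\sobo^{1,\infty}_{\mathrm{loc}}$. The minors then converge weakly* in $\lebe^\infty$. Hence $a_K$ and $\mathcal J$ are lower semicontinuous under locally uniform convergence. By the Arzel\`a--Ascoli theorem, $\mathcal J$ has a minimizer $P$ among the $1$-Lipschitz maps.

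Suppose that $a:=a_K(P)>0$. Apply Lemma~\ref{lem:step} to $f=P\circ\widetilde g$. The map $R\circ P$ is $1$-Lipschitz, and
\[
\mathcal J(R\circ P)-\mathcal J(P)\leq a^{1/j}\Big(t\nu\Big(\frac2{\omega_j}\Big)^{1/j}-\kappa\big(1-e^{-\frac t{2\nu}}\big)\Big).
\]
By the choice of $\kappa$, the right-hand side is negative for small $t$. This contradicts minimality. Therefore
\[
a_K(P)=0\qquad\text{and}\qquad\sup|P-\id|\leq\mathcal J(\id)\leq\kappa\Big(\int_E|M_j(\nabla g)|\dif x\Big)^{1/j}.
\]

\emph{Step 2. Exhaustion.} By the Lusin property of Sobolev maps, there are compact sets $K_1\subset K_2\subset\dots$ as in Step~1 that cover almost all of $E$. Let $P_l$ be the corresponding maps. A subsequence converges locally uniformly to a $1$-Lipschitz map $P$, which obeys the same displacement bound. Since $a_{K_i}(P_l)=0$ for $l\geq i$, lower semicontinuity gives $a_{K_i}(P)=0$ for every $i$.
\end{proof}

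\section{Trace-preserving extensions and Fubini-type theorems}\label{sec:layers}
From now on we assume \eqref{eq:monotone} and \eqref{eq:E}. We begin with the extension to a single cell. This is the only place where \eqref{eq:E} is used.

\begin{lemma}[Trace-preserving extension]\label{lem:ext}
Let $1\leq j\leq n-1$ and let $\sigma$ be a $(j+1)$-cell. Let $g$ be a Cartesian family on the proper faces of $\sigma$ with $\fint_{\partial\sigma}\Phi(\nabla g)\leq1$. Then there is a map $w$ on $\sigma$ that extends $g$ to a Cartesian family on all faces of $\sigma$ and satisfies
\begin{align}\label{eq:ext}
\fint_\sigma\Phi(\nabla w)\leq c\fint_{\partial\sigma}\Phi(\nabla g),\qquad c=c(n,N,\mathbf p).
\end{align}
\end{lemma}
\begin{proof}
Translations, and simultaneous dilations of domain and target, do not affect the statement. So let $\sigma=[-1,1]^{j+1}$ and let $g$ have mean zero on $\partial\sigma$. The traces match, so $g\in\sobo^{1,p_1}(\partial\sigma;\R^N)$. Poincar\'e's inequality for the convex, doubling function $V$ gives
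\begin{align}\label{eq:poinc}
\int_{\partial\sigma}V(g)\leq c\int_{\partial\sigma}V(\nabla g)\leq c\int_{\partial\sigma}\Phi(\nabla g).
\end{align}
Write $x=r\theta$ with $r=|x|_\infty$ and $\theta\in\partial\sigma$. Then $\dd x=r^j\dif r\dif\mathscr H^j(\theta)$, $|\nabla r|=1$ and $\|\nabla\theta\|\leq c/r$. In both cases below we define $w(x):=\Psi(r,g(\theta))$ for a locally Lipschitz map $\Psi$ with $\Psi(1,y)=y$. The resulting map lies in $\sobo^{1,1}(\sigma;\R^N)$ and has trace $g$.

\emph{Step 1. The case $j<p_1$.} By Morrey's embedding, $|g|\leq c$. Take $\Psi(r,y):=ry$. Then $\nabla w=\nabla g\,(r\nabla\theta)+g\otimes\nabla r$, and Lemma~\ref{lem:Phi}\ref{Pa},\ref{Pb} yield
\[
\Phi(\nabla w)\leq c\big(\Phi(\nabla g)+|g|^2\big)\leq c\big(\Phi(\nabla g)+V(g)\big).
\]
Together with \eqref{eq:poinc} this proves \eqref{eq:ext}.

\emph{Step 2. The case $j\geq p_1$: the outer part.} Now $j\geq2$. There is a $1$-Lipschitz map $P$ with
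\begin{align}\label{eq:P}
P(0)=0,\qquad\sup|P-\id|\leq c,\qquad\operatorname{rank}\nabla(P\circ g)\leq j-1\ \text{ a.e. on }\partial\sigma.
\end{align}
If $j>N$, take $P=\id$. If $j\leq N$, identify the open facets of $\sigma$ with disjoint cubes in $\R^j$, apply Theorem~\ref{thm:rank} and subtract $P(0)$. The displacement is bounded because $\int_{\partial\sigma}|M_j(\nabla g)|\leq c$ by Lemma~\ref{lem:Phi}\ref{Pd}. Define
\[
\Psi(r,y):=\begin{cases}(2r-1)y+(2-2r)P(y)&\text{if }\frac12\leq r\leq1,\\ P(y)&\text{if }0\leq r\leq\frac12.\end{cases}
\]
For $r>\frac12$, \eqref{eq:chain} gives
\[
\nabla w=B\,\nabla g\,\nabla\theta+2(g-P\circ g)\otimes\nabla r,\qquad\|B\|\leq1.
\]
By \eqref{eq:P} we have $|g-P\circ g|\leq\min\{2|g|,c\}$, and hence $|g-P\circ g|^2\leq cV(g)$. As in Step~1 we obtain $\Phi(\nabla w)\leq c(\Phi(\nabla g)+V(g))$. So the region $r>\frac12$ contributes an admissible amount to \eqref{eq:ext}.

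\emph{Step 3. The case $j\geq p_1$: the inner part.} For $r<\frac12$ we have $\nabla w=\nabla(P\circ g)\nabla\theta$. Put $\xi:=\nabla g(\theta)$. By \eqref{eq:P}, \eqref{eq:chain} and Lemma~\ref{lem:Phi}\ref{Pa},
\[
M_k(\nabla w)=0\ \text{ for }k\geq j,\qquad|M_k(\nabla w)|\leq cr^{-k}|M_k(\xi)|\ \text{ for }k\leq j-1.
\]
It therefore suffices to prove that
\begin{align}\label{eq:radial}
\int_0^1V_{p_k}\big(r^{-k}M_k(\xi)\big)\,r^j\dif r\leq c\,\Phi(\xi)\qquad\text{for }1\leq k\leq\min\{j-1,N\}.
\end{align}
For these $k$ we have $\gamma:=\max\{2,kp_k\}<j+1$. This uses $j\geq2$, together with $p_1\leq j$ if $k=1$ and with \eqref{eq:E} if $k\geq2$.

If $|\xi|\geq1$, then $V_{p_k}(r^{-k}M_k(\xi))\leq cr^{-\gamma}(1+|M_k(\xi)|^{p_k})\leq cr^{-\gamma}\Phi(\xi)$. If $|\xi|\leq1$, put $s:=|\xi|/r$. Then $r^{-k}|M_k(\xi)|\leq cs^k$, and so
\[
V_{p_k}\big(r^{-k}M_k(\xi)\big)\leq c(s^2+s^\gamma)\leq cr^{-\gamma}|\xi|^2\leq cr^{-\gamma}\Phi(\xi).
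\]
Since $\int_0^1r^{j-\gamma}\dif r<\infty$, we obtain \eqref{eq:radial}, and with it \eqref{eq:ext}.

\emph{Step 4. The graph has no additional boundary.} By \eqref{eq:stokes}, $T:=\gr_{g,\partial\sigma}$ is an integer rectifiable cycle of finite mass. The map $H(r,\theta,y):=(r\theta,\Psi(r,y))$ is locally Lipschitz and proper on $[0,1]\times\operatorname{spt}T$. Indeed, $g$ is bounded in the first case, and $\Psi(r,y)-y$ is bounded in the second. By Section~\ref{sec:graphs}, the push-forward of $[0,1]\times T$ under $H$ is $\gr_{w,\sigma}$, and so
\[
\partial\gr_{w,\sigma}=T-H(0,\cdot)_\#T.
\]
The last current acts by pull-back along $\theta\mapsto(0,\Psi(0,g(\theta)))$. This map is constant in the first case. In the second case its gradient has rank less than $j$ a.e., by \eqref{eq:P}. Either way the current vanishes, which is \eqref{eq:stokes} for $w$.
\end{proof}

Next we show that Cartesian maps can be restricted to generic lattices.

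\begin{lemma}[of Fubini-type]\label{lem:fubini}
Let $v\in\cart(Q_1)$ and $\delta>0$. For a.e.\ $b\in[0,\delta)^n$, the restrictions of $v$ to those cells of the lattice $b+\delta\mathbb Z^n$ that lie in $Q_1$ form a Cartesian family. Their gradients are the tangential parts of $\nabla v$.
\end{lemma}
\begin{proof}
The assertions on Sobolev regularity, gradients, integrability and traces follow from Fubini's theorem and smooth approximation in $\sobo^{1,1}$. It remains to check \eqref{eq:stokes}.

Fix a $j$-cell $\sigma$ with $j\geq1$, and $\chi\in\hold_c^\infty(\R^n)$ with $\sigma+\operatorname{spt}\chi\subset Q_1$. There is a smooth $(n-j)$-form $\alpha_\sigma$ with compact support in $Q_1$ such that
\[
\int\chi(b)\int_{\sigma+b}\beta\,\dif b=\int_{Q_1}\beta\wedge\alpha_\sigma
\]
for all integrable $j$-forms $\beta$. Define $\alpha_{\partial\sigma}$ in the same way. Stokes' theorem for smooth forms gives $\alpha_{\partial\sigma}=(-1)^j\dd\alpha_\sigma$. Hence, for every test form $\omega$ of degree $j-1$ on $\R^n\times\R^N$,
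\[
\int\chi(b)\Big(\gr_{v,\sigma+b}(\dd\omega)-\gr_{v,\partial\sigma+b}(\omega)\Big)\dif b=\gr_v\big(\dd(\omega\wedge\alpha_\sigma)\big)=0.
\]
Since $\chi$ is arbitrary, the bracket vanishes for a.e.\ $b$. To conclude, let $\omega$ run through a countable $\hold^1$-dense set and $\sigma$ through the cells of $\delta\mathbb Z^n$.
\end{proof}

The two lemmas combine to the following substitute for a cut-off function.

\begin{proposition}[Good layers]\label{prop:layer}
There are constants $c_0,c>0$, depending only on $n,N,\mathbf p$, with the following property. Let $0<\delta\leq\frac1{32}$ and let $v\in\cart(Q_1)$ satisfy
\[
\Xi:=\int_{Q_1}\Phi(\nabla v)+V\Big(\frac v\delta\Big)\dif x\leq c_0\delta^{n-1}.
\]
Then there are a closed cube $K$ with $Q_{1/2}\subset K\subset Q_1$ and maps $v^{\mathrm{in}},v^{\mathrm{out}}\in\cart(Q_1)$ such that
\begin{enumerate}
\item $v^{\mathrm{in}}=v$ on $K$, and $v^{\mathrm{in}}$ has compact support in $Q_1$;
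\item $v^{\mathrm{out}}=v$ on $Q_1\setminus K$;
\item $\displaystyle\int_{Q_1\setminus K}\Phi(\nabla v^{\mathrm{in}})\dif x+\int_K\Phi(\nabla v^{\mathrm{out}})\dif x\leq c\,\delta\,\Xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. Choosing a good boundary.} For a map $w$ on a cell $\sigma$ of positive dimension, put $e_w(\sigma):=\fint_\sigma\Phi(\nabla w)$, where the gradient is tangential. For a vertex $x$, put $e_w(x):=V(w(x)/\delta)$. The tangential minors of $v$ are among the minors of $\nabla v$. The cells of a lattice fall into $2^n$ classes of parallel cells. For each class, the integral over $b\in[0,\delta)^n$ of the sum of $e_v(\sigma)$ over its cells in $Q_1$ is at most $\Xi$. We may therefore fix $b$ as in Lemma~\ref{lem:fubini} with
\[
\sum_{\sigma\subset Q_1}e_v(\sigma)\leq2^{n+1}\delta^{-n}\Xi.
\]
Put $K_i:=b+[-i\delta,i\delta]^n$. There are at least $\frac1{8\delta}$ integers $i$ with $\frac58\leq i\delta\leq\frac78$. For these, $Q_{1/2}\subset K_i\subset K_{i+1}\subset Q_1$, and the boundaries $\partial K_i$ are pairwise disjoint. So one such cube $K=K_i$ satisfies
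\begin{align}\label{eq:good}
\sum_{\sigma\subset\partial K}e_v(\sigma)\leq c\,\delta^{1-n}\Xi\leq c\,c_0.
\end{align}

\emph{Step 2. Filling a layer.} Let $K'$ be either $K_{i+1}$ or $K_{i-1}$, and let $S$ be the closed shell between $\partial K$ and $\partial K'$. Set $w:=v$ on the cells of $\partial K$ and $w:=0$ on the cells of $\partial K'$. This defines $w$ at all vertices in $S$. On the remaining edges in $S$, interpolate linearly. On the remaining cells of dimensions $2,3,\dots,n$, in this order, apply Lemma~\ref{lem:ext}. By induction on the dimension, every cell $\tau\subset S$ satisfies
\begin{align}\label{eq:cell}
e_w(\tau)\leq c\sum_{\sigma\subset\tau\cap\partial K}e_v(\sigma).
\end{align}
By \eqref{eq:good} and \eqref{eq:cell}, the smallness hypothesis of Lemma~\ref{lem:ext} holds at each stage if $c_0$ is small. We obtain a Cartesian family on the cells of $S$. Every cell is a face of at most $2^n$ cubes of dimension $n$. Hence
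\[
\int_S\Phi(\nabla w)\dif x=\delta^n\sum_{\dim\tau=n}e_w(\tau)\leq c\,\delta\,\Xi.
\]

\emph{Step 3. Gluing.} With $K'=K_{i+1}$, let $v^{\mathrm{in}}$ be $v$ on $K$, $w$ on $S$ and $0$ elsewhere. With $K'=K_{i-1}$, let $v^{\mathrm{out}}$ be $0$ on $K'$, $w$ on $S$ and $v$ outside $K$. The traces match, so both maps belong to $\sobo^{1,1}(Q_1;\R^N)$.

Sum \eqref{eq:stokes} over the $n$-cells, so that interior facets cancel. The graph of $v^{\mathrm{in}}$ over $K_{i+1}$ then has the same boundary as the graph of the zero map over $K_{i+1}$. Likewise, the graph of $v^{\mathrm{out}}$ over $K$ has the same boundary as the graph of $v$ over $K$. Thus both maps are Cartesian, and (c) follows from Step~2.
\end{proof}

\section{Estimates for linearisations}\label{sec:lin}
Let $F$ satisfy \ref{H1}--\ref{H3}. Constants may now also depend on $F$ and on the bound $\Lambda$. Define the shifted integrand
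\[
F_A(\xi):=F(A+\xi)-F(A)-\langle F'(A),\xi\rangle.
\]

\begin{lemma}\label{lem:shift}
Let $|A|\leq\Lambda$. Then $F''(A)$ is Legendre--Hadamard elliptic, uniformly in $A$, and
\begin{align}\label{eq:shift}
|F_A(\xi)|+|F_A'(\xi)-F''(A)\xi|\leq c\,\Phi(\xi)\qquad\text{for all }\xi\in\R^{N\times n}.
\end{align}
Every minimizer $u$ on $\Omega$ satisfies $F'(\nabla u)\in\lebe^1(\Omega)$ and the Euler--Lagrange system $\operatorname{div}F'(\nabla u)=0$ in the sense of distributions.
\end{lemma}
\begin{proof}
Test \ref{H2} with $t\psi$, where $\psi\in\hold_c^\infty(Q_1;\R^N)$, and let $t\to0$. This gives
\[
\int F''(A)[\nabla\psi,\nabla\psi]\dif x\geq\ell_\Lambda\int|\nabla\psi|^2\dif x,
\]
which implies the ellipticity. In particular, $F$ is convex in each matrix entry. Each partial derivative of $F$ is therefore bounded by difference quotients of step $\pm1$. By \ref{H1} and Lemma~\ref{lem:Phi}\ref{Pb},
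\begin{align}\label{eq:Fprime}
|F'(z)|\leq c(1+\Phi(z)).
\end{align}
For $|\xi|\leq1$, \eqref{eq:shift} follows from Taylor's formula. For $|\xi|\geq1$ it follows from \ref{H1}, \eqref{eq:Fprime} and Lemma~\ref{lem:Phi}\ref{Pb},\ref{Pd}. Finally, $u+t\psi$ is a competitor for every $\psi\in\hold_c^\infty(\Omega;\R^N)$. By \eqref{eq:Fprime} and Lemma~\ref{lem:Phi}\ref{Pb} we may differentiate its energy at $t=0$ under the integral sign.
\end{proof}

\section{The Caccioppoli inequality of the second kind}\label{sec:cacc}
We use the two layers as in \cite{GK}, following the scheme of \textsc{Evans}~\cite{Evans}. Since the layers can be made thin, no hole-filling is needed.

\begin{theorem}[Caccioppoli inequality]\label{thm:cacc}
For every $\Lambda>0$ there are $\varepsilon_1,c>0$ with the following property. Let $u$ be a minimizer on $Q_r(x_0)$ and let $a$ be an affine map with $|\nabla a|\leq\Lambda$. If
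\[
\fint_{Q_r(x_0)}\Phi(\nabla(u-a))+V\Big(\frac{u-a}r\Big)\dif x\leq\varepsilon_1,
\]
then
\[
\fint_{Q_{r/2}(x_0)}\Phi(\nabla(u-a))\dif x\leq\frac18\fint_{Q_r(x_0)}\Phi(\nabla(u-a))\dif x+c\fint_{Q_r(x_0)}V\Big(\frac{u-a}r\Big)\dif x.
\]
\end{theorem}
\begin{proof}
Passing to $u(x_0+r\,\cdot)/r$, we may assume that $Q_r(x_0)=Q_1$. Put $A:=\nabla a$ and $v:=u-a\in\cart(Q_1)$. Let $\delta\leq\frac1{32}$ be fixed below. Since $V(v/\delta)\leq c\delta^{-\bar p}V(v)$, Proposition~\ref{prop:layer} applies if $\varepsilon_1$ is small in terms of $\delta$.

The map $a+v^{\mathrm{out}}$ is a competitor for $u$, and $\nabla(v^{\mathrm{out}}-v)$ has integral zero. Minimality thus gives
\[
\int_KF_A(\nabla v)\dif x\leq\int_KF_A(\nabla v^{\mathrm{out}})\dif x.
\]
The map $v^{\mathrm{in}}$ is admissible in \ref{H2}, and it equals $v$ on $K\supset Q_{1/2}$. Consequently,
\begin{align*}
\ell_\Lambda\int_{Q_{1/2}}\Phi(\nabla v)\dif x&\leq\int_{Q_1}F_A(\nabla v^{\mathrm{in}})\dif x\\
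&\leq\int_KF_A(\nabla v^{\mathrm{out}})\dif x+\int_{Q_1\setminus K}F_A(\nabla v^{\mathrm{in}})\dif x\\
&\leq c\,\delta\int_{Q_1}\Phi(\nabla v)\dif x+c\,\delta^{1-\bar p}\int_{Q_1}V(v)\dif x.
\end{align*}
The last step uses \eqref{eq:shift} and Proposition~\ref{prop:layer}(c), and its constant does not depend on $\delta$. It remains to fix $\delta$ with $2^nc\,\delta\leq\ell_\Lambda/8$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:poly}}\label{sec:proof}
\subsection{Distance to an $\mathbb A$-harmonic comparison map}
The next lemma is a form of $\mathbb A$-harmonic approximation, cf.~\textsc{Duzaar \& Steffen}~\cite{DS}. We give a direct proof that covers all $p_1>1$.

\begin{lemma}\label{lem:harm}
For every $\Lambda>0$ there is $c>0$, and for every $0<s<\frac14$ there is $\varepsilon_2\in(0,1]$, with the following property. Let $u$ be a minimizer on $Q_1$, let $a$ be affine with $|\nabla a|\leq\Lambda$, and let $v:=u-a$ satisfy $\mathcal E:=\int_{Q_1}\Phi(\nabla v)\dif x\leq\varepsilon_2$. Then there is a smooth map $h$ on $Q_{1/2}$ with
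\[
\sup_{Q_{1/2}}\big(|\nabla h|+|\nabla^2h|\big)\leq c\,\mathcal E^{1/2},\qquad\int_{Q_{1/2}}V(v-h)\dif x\leq c\,s\,\mathcal E.
\]
\end{lemma}
\begin{proof}
Put $A:=\nabla a$ and $\mathbb A:=F''(A)$. By Lemma~\ref{lem:shift}, all $\psi\in\hold_c^\infty(Q_1;\R^N)$ satisfy
\[
\Big|\int_{Q_1}\langle\mathbb A\nabla v,\nabla\psi\rangle\dif x\Big|=\Big|\int_{Q_1}\langle\mathbb A\nabla v-F_A'(\nabla v),\nabla\psi\rangle\dif x\Big|\leq c\,\mathcal E\,\|\nabla\psi\|_{\lebe^\infty}.
\]
Let $v_s$ be the mollification of $v$ at scale $s$. Then $|\operatorname{div}(\mathbb A\nabla v_s)|\leq cs^{-n-1}\mathcal E$ in $Q_{3/4}$. By \ref{L1}, there is a solution $h$ of $\operatorname{div}(\mathbb A\nabla h)=0$ in $Q_{3/4}$ with
\begin{align}\label{eq:close}
\|v_s-h\|_{\sobo^{1,\infty}(Q_{3/4})}\leq cs^{-n-1}\mathcal E.
\end{align}
Jensen's inequality and Lemma~\ref{lem:Phi}\ref{Pd} give
\[
\int_{Q_{3/4}}V(v-v_s)\dif x\leq\int_{Q_1}V(s\nabla v)\dif x\leq s\,\mathcal E,\qquad\int_{Q_{3/4}}|\nabla v_s|\dif x\leq c\,\mathcal E^{1/2}.
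\]
Choose $\varepsilon_2:=s^{2n+3}$. Then the right-hand side of \eqref{eq:close} is at most $c(s\mathcal E)^{1/2}$. Both assertions follow, the first one by \ref{L2}.
\end{proof}

\subsection{Excess decay}
\begin{proposition}[Excess decay]\label{prop:decay}
For every $\Lambda>0$ there is $c_*>0$, and for every $\tau=2^{-J}$ with $J\in\mathbb N$ there is $\varepsilon_3>0$, with the following property. If $u$ is a minimizer on $Q_r(x_0)$ with $|(\nabla u)_{x_0,r}|\leq\Lambda$ and $\Ex[u;x_0,r]\leq\varepsilon_3$, then
\[
\Ex[u;x_0,\tau r]\leq c_*\tau^2\,\Ex[u;x_0,r].
\]
\end{proposition}
\begin{proof}
Let $Q_r(x_0)=Q_1$ and $\Ex:=\Ex[u;0,1]$. No constant in this proof depends on $\tau$. Apply Lemma~\ref{lem:harm} with $a(x)=(\nabla u)_{0,1}x$ and $s:=\tau^{n+\bar p+2}$, and put
\[
\widetilde a(x):=a(x)+h(0)+\nabla h(0)x.
\]
For small $\varepsilon_3$ we have $|\nabla\widetilde a-\nabla a|\leq c\,\Ex^{1/2}\leq1$. For $1\leq i\leq J$ and $\rho=2^{-i}$ define
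\[
e_i:=\fint_{Q_\rho}\Phi(\nabla(u-\widetilde a))\dif x,\qquad d_i:=\fint_{Q_\rho}V\Big(\frac{u-\widetilde a}\rho\Big)\dif x.
\]
Lemma~\ref{lem:Phi}\ref{Pb} gives $e_1\leq c\,\Ex$. Lemma~\ref{lem:harm} and Taylor's formula for $h$ give
\[
d_i\leq c\rho^{-n-\bar p}s\,\Ex+c\rho^2\,\Ex\leq c\,4^{-i}\Ex.
\]
As long as $e_i+d_i\leq\varepsilon_1$, Theorem~\ref{thm:cacc}, used with $\Lambda+1$, yields
\[
e_{i+1}\leq\tfrac18e_i+c\,4^{-i}\Ex.
\]
By induction, $e_i\leq c\,4^{-i}\Ex$ for all $i\leq J$. This bound also preserves the smallness condition if $\varepsilon_3$ is small. Finally, $|(\nabla u)_{0,\tau}-\nabla\widetilde a|\leq c\,e_J^{1/2}\leq1$ by Lemma~\ref{lem:Phi}\ref{Pd}. Hence Lemma~\ref{lem:Phi}\ref{Pb} gives $\Ex[u;0,\tau]\leq c\,e_J\leq c\,\tau^2\Ex$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $c_*$ be the constant of Proposition~\ref{prop:decay} for the bound $\Lambda+1$, and fix $\tau=2^{-J}$ with $c_*\tau\leq1$. Let $x\in Q_{r/2}(x_0)$ and $r_i:=\tau^ir/2$. By Lemma~\ref{lem:Phi}\ref{Pb},\ref{Pd},
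\[
|(\nabla u)_{x,r_0}|\leq\Lambda+c\,\varepsilon_\Lambda^{1/2},\qquad\Ex[u;x,r_0]\leq c\,\varepsilon_\Lambda.
\]
Moreover, whenever $\Ex[u;x,r_i]\leq1$,
\[
|(\nabla u)_{x,r_{i+1}}-(\nabla u)_{x,r_i}|\leq c\tau^{-n}\Ex[u;x,r_i]^{1/2}.
\]
If $\varepsilon_\Lambda$ is small enough, induction and Proposition~\ref{prop:decay} therefore give
\[
\Ex[u;x,r_i]\leq c\,\tau^i\varepsilon_\Lambda\quad\text{and}\quad|(\nabla u)_{x,r_i}|\leq\Lambda+1\qquad\text{for all }i\geq0.
\]
It follows that
\[
\fint_{Q_\rho(x)}|\nabla u-(\nabla u)_{x,\rho}|\dif y\leq c\Big(\frac\rho r\Big)^{1/2}\qquad\text{for all }x\in Q_{r/2}(x_0),\ 0<\rho\leq\frac r2.
\]
By Campanato's theorem, $\nabla u$ is H\"older continuous in $Q_{r/2}(x_0)$. By Lemma~\ref{lem:shift}, $u$ solves a Legendre--Hadamard elliptic system with smooth coefficients. Difference quotients and Schauder estimates \cite[Ch.~10]{Giusti} then show that $u\in\hold^\infty(Q_{r/2}(x_0);\R^N)$.

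Now let $u$ be a local minimizer in $\Omega$. At each $x\notin\Sigma_u$ the first part applies at some small radius, so $u$ is smooth near $x$. Conversely, if $u$ is smooth near $x$, then $x\notin\Sigma_u$. Hence $\Sigma_u$ is relatively closed.

Almost every $x\in\Omega$ is an $\lebe^{p_k}$-Lebesgue point of $M_k(\nabla u)$ for every $k$. At such a point $(\nabla u)_{x,r}\to\nabla u(x)$, and Lemma~\ref{lem:Phi}\ref{Pc} gives $\fint_{Q_r(x)}\Phi(\nabla u-\nabla u(x))\dif y\to0$. By Lemma~\ref{lem:Phi}\ref{Pb}, also $\Ex[u;x,r]\to0$. Thus $\mathscr L^n(\Sigma_u)=0$.\qed

\subsection{Proof of Corollary~\ref{cor:poly}}
Hypotheses \ref{H1} and \ref{H3} are immediate. For \ref{H2}, let $|A|\leq\Lambda$ and put
\begin{align*}
&X:=M(A),\qquad Y(\xi):=M(A+\xi)-M(A),\\
&\Gamma(\xi):=G(X+Y(\xi))-G(X)-\langle G'(X),Y(\xi)\rangle.
\end{align*}
We claim that $\Gamma\geq\ell_\Lambda\Phi$ for some $\ell_\Lambda>0$. All exponents exceed $1$, so the first line of \eqref{eq:G} provides $R=R(\Lambda)$ such that $\Gamma\geq\frac1c\sum_k(1+|Y_k|^{p_k})$ whenever $|Y|\geq R$. For such $\xi$ the claim follows from Lemma~\ref{lem:Phi}\ref{Pc}. If $|Y|\leq R$, then $Y_1=\xi$ is bounded, and the second line of \eqref{eq:G} gives $\Gamma\geq\frac1c|\xi|^2$. Now the claim follows from Lemma~\ref{lem:Phi}\ref{Pd}.

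By \eqref{eq:expand}, $Y(\xi)$ is linear in $M(\xi)$. So \eqref{eq:null} gives $\int_{Q_1}Y(\nabla\varphi)\dif x=0$ for compactly supported $\varphi\in\cart(Q_1)$. Integrating $\Gamma(\nabla\varphi)\geq\ell_\Lambda\Phi(\nabla\varphi)$ proves \ref{H2}.

Let $(u_l)$ be a minimizing sequence. By \eqref{eq:G}, each $M_k(\nabla u_l)$ is bounded in $\lebe^{p_k}(\Omega')$. In particular, $u_l-u_0$ is bounded in $\sobo_0^{1,p_1}(\Omega';\R^N)$, and a subsequence converges in $\lebe^1$. By the closure theorem and the convexity of $G$, the limit is admissible and minimizing. Any minimizer in this class is a minimizer on $\Omega$, so Theorem~\ref{thm:main} applies.\qed

\subsection{A consequence of Theorem~\ref{thm:rank}}
\textsc{Laczkovich}~\cite{Lac} asked whether every set of positive measure in $\R^N$ admits a Lipschitz map onto a cube. The planar case is due to \textsc{Preiss}, see \cite{ACP}. The case $j=N$, $g=\id$ of Theorem~\ref{thm:rank} gives a positive answer in all dimensions. We record this because the deduction is immediate, and we make no claim of priority for it.

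\begin{corollary}
If $S\subset\R^N$ is measurable and $\mathscr L^N(S)>0$, then there is a Lipschitz map $\R^N\to\R^N$ that maps $S$ onto a closed cube.
\end{corollary}
\begin{proof}
In this proof the cubes $Q_r$ lie in $\R^N$. After rescaling at a density point, $S$ contains a compact set $S'$ such that $E:=Q_1\setminus S'$ satisfies $\kappa\mathscr L^N(E)^{1/N}<\frac12$. Theorem~\ref{thm:rank} provides a $1$-Lipschitz map $P$ with $\sup|P-\id|<\frac12$ and $\det\nabla P=0$ a.e.\ in $E$. By the area formula, $P(E)$ is a nullset.

For $y\in\overline Q_{1/2}$, the map $x\mapsto y+x-P(x)$ sends $\overline Q_1$ into $Q_1$. By Brouwer's theorem it has a fixed point, so $y\in P(Q_1)$. Hence the compact set $P(S')$ contains almost every point of $\overline Q_{1/2}$, and therefore every point. Now compose $P$ with the nearest point projection onto $\overline Q_{1/2}$.
\end{proof}

\end{document}
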